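\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem{dfn}[thrm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Rn}{\mathbb R^n}
\newcommand{\ve}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\MM}{\mathcal M^+}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}

\begin{document}

\title[Two-phase gradient bounds and monotonicity]{Two-phase gradient bounds and monotonicity for the $p$-Laplacian and its normalized evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{center}
\textbf{Abstract}
\end{center}

\medskip

We prove a theorem of Alt-Caffarelli-Friedman type for the $p$-Laplacian and for the evolution equation \eqref{p} below. It holds in every dimension, and the two phases may have different exponents $p,q\in(1,\infty)$. It consists of a local bound for a weighted product of the two phases, and of a sharp Gaussian monotonicity formula. We deduce the Friedland-Hayman inequality for $p$-harmonic functions, with its case of equality, and the classification of two-phase blow-ups. We also obtain the optimal Lipschitz regularity in nonlinear elliptic and parabolic two-phase free boundary problems. In particular, minimizers of $\int |Dw^+|^p+|Dw^-|^q$ are locally Lipschitz for all $p$ and $q$.

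\medskip

\section{Introduction}

In a cylinder of $\R^{n+1}$, $n\ge 2$, we consider the equation
\begin{equation}\label{p}
u_t=\Delta_p^N u:=|Du|^{2-p}\operatorname{div}(|Du|^{p-2}Du),\qquad 1<p<\infty .
\end{equation}
It reduces to the heat equation for $p=2$, it tends to the level set mean curvature flow as $p\to1$, and its stationary solutions are the $p$-harmonic functions. Banerjee and Garofalo \cite{BG} discovered that Struwe's monotonicity formula \cite{S} survives the passage from the heat equation to \eqref{p}. Solutions of \eqref{p} are now known to have a H\"older continuous gradient \cite{JS} and a bounded time derivative \cite{LY}.

The heat equation has a second Gaussian monotonicity formula, due to Caffarelli \cite{C1}. It is the parabolic form of the formula of Alt, Caffarelli and Friedman \cite{ACF}, and it concerns two nonnegative subsolutions with disjoint supports. Both formulas show that the product of the slopes of the two functions at a common boundary point is bounded. This fact gives the optimal regularity in two-phase free boundary problems, and it identifies the blow-ups, see \cite{CS}. In the elliptic case it rests on the inequality of Friedland and Hayman \cite{FH}: if two positive homogeneous harmonic functions live in disjoint cones and vanish on their boundaries, then their degrees add up to at least $2$.

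The lack of such a theorem for nonlinear operators is a well-known obstacle, and several authors have found ways around it in particular problems. Dipierro and Karakhanyan \cite{DK} proved the Lipschitz continuity of minimizers of the two-phase Bernoulli functional for the $p$-Laplacian. De Silva and Savin \cite{DS} treated viscosity solutions for fully nonlinear operators with the free boundary condition $w_\nu^+=G(w_\nu^-)$, when $G$ is asymptotically linear or $n=2$. For the functional $\int|Dw^+|^p+|Dw^-|^q$, Colombo, Kim and Shahgholian \cite{CKS} proved that minimizers are H\"older continuous, and almost Lipschitz bounds for $p$ close to $q$ were obtained in \cite{KS}. To the best of our knowledge, the Lipschitz continuity for general $p\ne q$ was open, and so were the product bound and the Friedland-Hayman inequality for $p\neq2$ in higher dimensions.

We prove all three. Let $u,v\ge0$ satisfy $uv=0$, $u_t\le\Delta_p^Nu$ and $v_t\le\Delta_q^Nv$. Our main estimate is
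\begin{equation}\label{main}
u(x,t)^{\theta}\,v(y,t)^{1-\theta}\le C\,\|u\|_\infty^{\theta}\|v\|_\infty^{1-\theta}\,|x-y|,
\qquad \theta=\frac{\sqrt{p-1}}{\sqrt{p-1}+\sqrt{q-1}},
\end{equation}
in the interior. It fails for every other value of $\theta$. The proof uses no energy and no symmetrization. We show that the supremum of the left-hand side of \eqref{main} over $|x-y|\le s$ behaves as a subsolution of a one-dimensional heat equation in $(s,t)$. The same argument applies to homogeneous, rotation invariant, fully nonlinear operators, such as those of Pucci.

The plan of the paper is the following. Section \ref{S:pre} contains the definitions. In Section \ref{S:mp} we establish the two-point maximum principle on which the rest depends. In Section \ref{S:bound} we prove \eqref{main}, see Theorem \ref{T:main}. Section \ref{S:mon} is devoted to the monotonicity formula, Theorem \ref{T:mon}, which is a two-phase companion of the formula in \cite{BG}. In Section \ref{S:fh} we prove that the degrees $k_1,k_2$ of a $p$-harmonic and a $q$-harmonic function in disjoint cones satisfy
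\[
\sqrt{p-1}\,(k_1-1)+\sqrt{q-1}\,(k_2-1)\ge0,
\]
with equality only for complementary half-spaces, see Theorem \ref{T:fh}. We then classify the blow-ups at two-phase points in Theorem \ref{T:blow}. Section \ref{S:lip} contains the applications. Theorem \ref{T:fb} gives the Lipschitz continuity in parabolic and elliptic two-phase problems, with no restriction on the growth rate of $G$. Corollary \ref{C:min} covers the minimizers of \cite{CKS}, and Theorem \ref{T:sp} extends to \eqref{p} Caffarelli's uniform estimate \cite{C2} for the two-phase combustion problem.

Our method has several ancestors. The doubling of variables with a concave modulus is that of Ishii and Lions \cite{IL}, and its probabilistic counterpart is the mirror coupling \cite{LR}. That a modulus of continuity satisfies a one-dimensional equation is an idea of Andrews and Clutterbuck, see \cite{AC}. Maximum principles for nonlinear means of solutions at different points go back to Korevaar \cite{K}. What we add is their use for the geometric mean of two disjoint phases, with weights matched to the two operators. We stress that our monotone quantity is built from a supremum over pairs of points. We do not claim that a product of energy integrals, as in \cite{ACF}, is monotone.

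\section{Preliminaries}\label{S:pre}

We write $Q_r=B_r\times(-r^2,0)$, and $D$, $D^2$ denote derivatives in the space variables. Throughout, $1<p,q<\infty$ and
\[
a=\sqrt{p-1},\qquad b=\sqrt{q-1},\qquad \theta=\frac a{a+b},\qquad \kappa=(a+b)^2 .
\]
For a unit vector $\nu$ we let
\[
S_p(\nu)=I+(a-1)\,\nu\otimes\nu,\qquad S_q(\nu)=I+(b-1)\,\nu\otimes\nu .
\]
Then $\Delta_p^Nu=\tr(S_p\,D^2u\,S_p)$, where $S_p$ is evaluated at $Du/|Du|$.

It costs nothing to replace the trace by a function $F$ on the symmetric matrices such that
\begin{equation}\label{F}
F(sX)=sF(X),\qquad F(O^TXO)=F(X),\qquad F(X)-F(Y)\le\MM(X-Y)
\end{equation}
for all $s>0$ and all orthogonal $O$. Here $\MM(X)=\Lambda\tr X^+-\lambda\tr X^-$ is the Pucci operator, with $0<\lambda\le\Lambda$. The function $\tilde F(X)=-F(-X)$ also satisfies \eqref{F}, and
\begin{equation}\label{FF}
F(X)+\tilde F(Y)\le\MM(X+Y).
\end{equation}
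We set
\[
\NN_pu=F(S_p\,D^2u\,S_p),\qquad \tilde\NN_qv=\tilde F(S_q\,D^2v\,S_q).
\]
The main case is $F=\tr$, where we take $\lambda=\Lambda=1$ and the operators are $\Delta_p^N$ and $\Delta_q^N$. For $p=q=2$ we obtain the fully nonlinear operators $F(D^2u)$ and $\tilde F(D^2v)$. Unless otherwise stated, constants depend only on $n,p,q,\lambda,\Lambda$.

Differential inequalities are meant in the viscosity sense, and they are tested only with $C^2$ functions whose spatial gradient does not vanish at the contact point. This is weaker than the definitions in \cite{BG}. By \cite{JLM}, a continuous weak solution of $\operatorname{div}(|Du|^{p-2}Du)\ge0$ satisfies $\Delta_p^Nu\ge0$ in this sense. We regard it as a subsolution of \eqref{p} which does not depend on $t$.

\begin{dfn}\label{D:pair}
Two continuous functions $u,v\ge0$ form an \emph{admissible pair} if $uv=0$ and, at interior points of their domain,
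\[
u_t\le\NN_pu\ \text{ in }\{u>0\},\qquad v_t\le\tilde\NN_qv\ \text{ in }\{v>0\}.
\]
For such a pair we put $W(x,y,t)=u(x,t)^\theta\,v(y,t)^{1-\theta}$.
\end{dfn}

Note that $W(x,x,t)=0$. Admissibility is preserved by parabolic dilations, by locally uniform limits, and by multiplying $u$ and $v$ by two positive constants. We use the theorem of sums in the following form.

\begin{lemma}\label{L:sums}
Let $U,V$ be continuous and $\Psi\in C^2$. Suppose that $U(x,t)+V(y,t)-\Psi(x,y,t)$ has a local maximum at $(x_0,y_0,t_0)$. Then there are $C^2$ functions $\varphi_j,\psi_j$, touching $U,V$ from above at points which tend to $(x_0,t_0)$, $(y_0,t_0)$, such that at these points
\[
D\varphi_j\to D_x\Psi,\qquad D\psi_j\to D_y\Psi,\qquad \p_t\varphi_j+\p_t\psi_j\to\Psi_t,
\]
\[
\begin{pmatrix}D^2\varphi_j&0\\0&D^2\psi_j\end{pmatrix}\le D^2\Psi+o(1)I .
\]
The derivatives of $\Psi$ are taken at $(x_0,y_0,t_0)$, and $D^2\Psi$ is the Hessian in $(x,y)$.
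\end{lemma}

\begin{proof}
Make the maximum strict by adding a quartic term to $\Psi$, and maximize $U(x,t)+V(y,s)-\Psi(x,y,t)-j(t-s)^2$. Apply \cite[Theorem 3.2]{CIL} in the variables $(x,t)$ and $(y,s)$. It bounds the Hessians by $A+\ve A^2$, where $A$ is the Hessian of the penalization, and we choose $\ve\|A\|^2\le1/j$. Finally, restrict the inequality to the space directions, and approximate the limiting superjets by actual ones.
\end{proof}

\section{A two-point maximum principle}\label{S:mp}

For $x\ne y$ we write $d=|x-y|$ and $e=(x-y)/d$. Let $\Phi(x,y,t)$ be a positive $C^2$ function. We call a point \emph{regular} if $D_x\Phi$ and $D_y\Phi$ are nonzero there, and their directions $\nu_1$, $\nu_2$ are different. At such a point let $O$ be the reflection in the hyperplane orthogonal to $\nu_1-\nu_2$, which exchanges $\nu_1$ and $\nu_2$. Define $\Sigma:\Rn\to\R^{2n}$ by
\begin{equation}\label{Sigma}
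\Sigma\xi=\big(S_p(\nu_1)\xi,\ S_q(\nu_2)O\xi\big),
\end{equation}
and let
\begin{equation}\label{H}
\HH[\Phi]=\MM\Big(\Sigma^TD^2\Phi\,\Sigma+ab\,\frac{(|D_x\Phi|-|D_y\Phi|)^2}{\Phi}\,\nu_1\otimes\nu_1\Big).
\end{equation}

\begin{lemma}\label{L:key}
Let $(u,v)$ be an admissible pair. If $W-\Phi$ has a nonnegative interior local maximum at a regular point, then $\Phi_t\le\HH[\Phi]$ at that point.
\end{lemma}

\begin{proof}
Let $c\ge0$ be the value of the maximum, so that $W=\Phi+c>0$ at the point. We apply Lemma \ref{L:sums} to
\[
U=\theta\log u,\qquad V=(1-\theta)\log v,\qquad \Psi=\log(\Phi+c).
\]
The function $e^{\varphi_j/\theta}$ touches $u$ from above, and $e^{\psi_j/(1-\theta)}$ touches $v$ from above. By the homogeneity of $F$,
\begin{align*}
\p_t\varphi_j&\le F\Big(S_p\big(D^2\varphi_j+\tfrac1\theta D\varphi_j\otimes D\varphi_j\big)S_p\Big),\\
\p_t\psi_j&\le\tilde F\Big(S_q\big(D^2\psi_j+\tfrac1{1-\theta}D\psi_j\otimes D\psi_j\big)S_q\Big),
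\end{align*}
where $S_p,S_q$ are evaluated at the directions of $D\varphi_j,D\psi_j$. We conjugate the second matrix by the reflection which exchanges these directions, add the inequalities, use \eqref{FF}, and let $j\to\infty$. With $P_1=|D_x\Psi|$ and $P_2=|D_y\Psi|$, we find
\[
\Psi_t\le\MM\Big(\Sigma^TD^2\Psi\,\Sigma+\Big(\frac{a^2P_1^2}\theta+\frac{b^2P_2^2}{1-\theta}\Big)\nu_1\otimes\nu_1\Big).
\]
Now $D^2\Psi=D^2\Phi/W-D\Psi\otimes D\Psi$, and $\Sigma^TD\Psi=(aP_1+bP_2)\nu_1$. Our choice of $\theta$ gives
\[
\frac{a^2P_1^2}\theta+\frac{b^2P_2^2}{1-\theta}-(aP_1+bP_2)^2=ab\,(P_1-P_2)^2 .
\]
Multiplying by $W$, and using $W\ge\Phi$, we reach the conclusion.
\end{proof}

The additive version of this lemma is the usual argument of \cite{IL}.

\begin{lemma}\label{L:add}
Let $U,\bar U$ be continuous, and suppose that $U(x,t)-\bar U(y,t)-\Phi$ has a local maximum at a regular point $(x_0,y_0,t_0)$. Assume that $U_t\le\NN_pU$ near $(x_0,t_0)$. Assume also that $\psi_t\ge\NN_p\psi-c$ whenever $\psi$ touches $\bar U$ from below near $(y_0,t_0)$ with gradient close to $-D_y\Phi$. Then $\Phi_t\le\HH[\Phi]+c$, where $\HH$ is computed with $q=p$.
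\end{lemma}

\begin{proof}
Apply Lemma \ref{L:sums} to $U$, $-\bar U$ and $\Phi$. We have $\p_t\varphi_j\le\NN_p\varphi_j$ and $\p_t\psi_j\le\tilde\NN_p\psi_j+c$. As before, this gives $\Phi_t\le\MM(\Sigma^TD^2\Phi\,\Sigma)+c$.
\end{proof}

We next compute $\HH$. Suppose first that $\Phi=\phi(d,t)$, with $\phi'=\p_d\phi>0$. Then $\nu_1=e$, $\nu_2=-e$, and $\Sigma$ equals
\begin{equation}\label{Sigma0}
\Sigma_0\xi=\big(\xi^\perp+a(\xi\cdot e)e,\ \xi^\perp-b(\xi\cdot e)e\big),\qquad \xi^\perp=\xi-(\xi\cdot e)e .
\end{equation}
The two components differ by $(a+b)(\xi\cdot e)e$, and $|D_x\Phi|=|D_y\Phi|$. Hence
\begin{equation}\label{1d}
\Sigma_0^TD^2\Phi\,\Sigma_0=\kappa\,\phi''\,e\otimes e,\qquad \HH[\Phi]=\MM(\kappa\,\phi''\,e\otimes e).
\end{equation}
To localize we need a perturbation of \eqref{1d}. We consider profiles $\phi$ on an interval $(0,d_1]$, $d_1\le1$, such that
\begin{equation}\label{prof}
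\phi(0^+)=0,\qquad \tfrac12\le\phi'\le1,\qquad -\tfrac1d\le\phi''\le0 .
\end{equation}

\begin{lemma}\label{L:pert}
There are $\eta_0,C>0$ with the following property. Let $\Phi=\phi(d)\,\Xi(x,t)$, with $\phi$ as in \eqref{prof} and $\Xi>0$. Suppose that at some point
\[
d\,|D\Xi|+d^2|D^2\Xi|\le\eta\,\Xi,\qquad \eta\le\eta_0 .
\]
Then this point is regular, $|D_y\Phi|\ge\Xi/2$, and
\[
\HH[\Phi]\le\Xi\,\big(\lambda\kappa\,\phi''+C\eta/d\big).
\]
\end{lemma}

\begin{proof}
Since $d/2\le\phi\le d$, we have
\[
D_y\Phi=-\Xi\,\phi'e,\qquad D_x\Phi=\Xi\,(\phi'e+O(\eta)).
\]
Thus $\nu_2=-e$, $\nu_1=e+O(\eta)$ and $\Sigma=\Sigma_0+O(\eta)$. The last term inside $\MM$ in \eqref{H} is $O(\Xi\eta^2/d)$. Moreover,
\[
D^2\Phi=\Xi\,\big(D^2[\phi(d)]+O(\eta/d)\big),\qquad D^2[\phi(d)]=O(1/d).
\]
By \eqref{1d}, the matrix in \eqref{H} equals $\Xi\,(\kappa\phi''e\otimes e+O(\eta/d))$.
\end{proof}

Fix a smooth function $0\le\zeta\le1$ which equals $1$ on $Q_1$ and is supported in $B_{3/2}\times(-2,1)$. Let $\phi$ satisfy \eqref{prof}, with $d_1\le1/4$ and $\phi''\le-\frac18d^{-1/2}$. For $L,\sigma>0$ we define
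\begin{equation}\label{barrier}
\Phi=L\,\phi(d)\,\zeta(x,t)^{-2}e^{\sigma/|t|}\quad\text{on}\quad \mathcal D=\{\zeta(x,t)>0,\ t<0,\ 0<d\le d_1\}.
\end{equation}

\begin{lemma}\label{L:bar}
Given $M>0$, there is $L_0$, independent of $\phi$ and $\sigma$, such that the following holds for $L\ge L_0$. Let $Z$ be continuous on $\overline B_2\times\overline B_2\times[-4,0]$, with $Z\le M$ and $Z(x,x,t)\le0$. If $\sup_{\mathcal D}(Z-\Phi)>0$, then the supremum is attained at a regular point, where
\begin{equation}\label{strict}
d<\tfrac14,\qquad |D_y\Phi|\ge\tfrac L2,\qquad \HH[\Phi]-\Phi_t\le\tfrac12\lambda\kappa L\,\phi''<0 .
\end{equation}
\end{lemma}

\begin{proof}
Along a maximizing sequence $d$ stays away from $0$, because $Z$ is uniformly continuous. Since $\Phi\le M$ along the sequence, $\zeta$ and $|t|$ also stay away from $0$. So the supremum is attained, at a point where $Ld\le2M\zeta^2$. In particular $d\le2M/L$, and $1/\zeta\le C(Ld)^{-1/2}$, where $C$ now depends also on $M$.

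Let $\Xi=L\zeta^{-2}e^{\sigma/|t|}\ge L$. The hypothesis of Lemma \ref{L:pert} holds with $\eta=C\sqrt{d/L}$. As $e^{\sigma/|t|}$ increases with $t$, we also have $\Phi_t\ge-C\,\Xi\,d/\zeta\ge-C\,\Xi\,\eta$. Therefore
\[
\HH[\Phi]-\Phi_t\le\Xi\,\big(\lambda\kappa\phi''+CL^{-1/2}d^{-1/2}\big).
\]
Since $\phi''\le-\frac18d^{-1/2}$, this gives \eqref{strict} for large $L$.
\end{proof}

\section{Two-phase gradient bounds}\label{S:bound}

We can now prove the main estimate.

\begin{thrm}[Two-phase gradient bound]\label{T:main}
Let $(u,v)$ be an admissible pair in $\overline{Q_2}$. Then, for all $(x,t),(y,t)\in Q_1$,
\[
u(x,t)^\theta\,v(y,t)^{1-\theta}\le C\,\Big(\sup_{Q_2}u\Big)^{\theta}\Big(\sup_{Q_2}v\Big)^{1-\theta}|x-y|,
\]
where $C$ depends only on $n,p,q,\lambda,\Lambda$.
\end{thrm}

\begin{proof}
We may assume that both suprema equal $1$. Take $\Phi$ as in \eqref{barrier}, with $\phi(d)=d-\frac13d^{3/2}$, $d_1=1/4$, and $L=L_0$ from Lemma \ref{L:bar} for $M=1$. If $W-\Phi$ were positive somewhere in $\mathcal D$, it would have a positive interior maximum at a regular point where $\Phi_t>\HH[\Phi]$. This contradicts Lemma \ref{L:key}. Hence $W\le\Phi$ in $\mathcal D$. Letting $\sigma\to0$, we obtain the estimate for $|x-y|\le1/4$. For $|x-y|>1/4$ it is trivial.
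\end{proof}

In particular, if $u$ is $p$-subharmonic and $v$ is $q$-subharmonic in $B_2$, and both are continuous, nonnegative and bounded by $1$, with $uv=0$, then
\begin{equation}\label{acf}
\Big(\frac1r\sup_{B_r}u\Big)^{\sqrt{p-1}}\Big(\frac1r\sup_{B_r}v\Big)^{\sqrt{q-1}}\le C,\qquad 0<r<1 .
\end{equation}
For $p=q=2$ this is the bound which one derives from the formula in \cite{ACF}.

\begin{rmrk}\label{R:theta}
The weight $\theta$ cannot be changed. By \cite{Kr}, \cite{A}, for $k$ near $1$ there is a positive $p$-harmonic function, homogeneous of degree $k$, which vanishes on the sides of a planar sector of opening
\[
\pi\Big(1-(k-1)\Big[k\Big(k-\frac{p-2}{p-1}\Big)\Big]^{-1/2}\Big).
\]
For complementary sectors of openings $\pi+\delta$ and $\pi-\delta$, with exponents $p$ and $q$, the degrees are therefore
\[
k_1=1-\frac\delta{\pi a}+O(\delta^2),\qquad k_2=1+\frac\delta{\pi b}+O(\delta^2).
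\]
If $\theta'\ne\theta$, then $\theta'k_1+(1-\theta')k_2<1$ for small $\delta$ of a suitable sign. So Theorem \ref{T:main} fails with $\theta'$ in place of $\theta$.
\end{rmrk}

\section{Monotonicity}\label{S:mon}

In this section $F=\tr$. We denote by $P_\tau$ the semigroup of the equation $h_t=\kappa h_{ss}$ on the half-line $s>0$, with the condition $h(0,t)=0$. For an admissible pair in the whole space we let
\[
\omega(s,t)=\sup_{|x-y|\le s}u(x,t)^\theta\,v(y,t)^{1-\theta}.
\]

\begin{thrm}[Two-phase monotonicity formula]\label{T:mon}
Let $(u,v)$ be an admissible pair which is uniformly continuous on $\Rn\times[0,T]$. Then
\begin{equation}\label{semi}
\omega(\cdot,t)\le P_{t-t_1}\,\omega(\cdot,t_1),\qquad 0\le t_1\le t\le T .
\end{equation}
Consequently, the function
\[
\mathcal E(t)=\frac1{2\sqrt\pi\,[\kappa(T-t)]^{3/2}}\int_0^\infty s\,\omega(s,t)\exp\Big(-\frac{s^2}{4\kappa(T-t)}\Big)ds
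\]
is non-increasing on $[0,T)$, and $\limsup_{s\to0}\omega(s,T)/s\le\mathcal E(t)$.
\end{thrm}

\begin{proof}
Let $m(s)\le C(1+s)$ be a modulus of continuity of $u$ and $v$. If $W(x,y,t)>0$, then $u(y,t)=v(x,t)=0$, and so
\begin{equation}\label{mod}
u(x,t)\le m(d),\qquad v(y,t)\le m(d).
\end{equation}
It follows that $\omega$ is continuous and $\omega(s,t)\le m(s)$. The function $h(\cdot,t)=P_{t-t_1}\omega(\cdot,t_1)$ is continuous for $t\ge t_1$ and smooth for $t>t_1$. It is nonnegative and non-decreasing in $s$, since the odd extension of $\omega(\cdot,t_1)$ is non-decreasing. For $\ve>0$ put
\[
\phi(s,t)=h(s,t)+\ve\Big(s^2+3\kappa t+\frac1{T-t}\Big).
\]
Then $\phi_s>0$ and $\phi_t>\kappa\phi_{ss}$ for $s>0$ and $t_1<t<T$.

Suppose that $W(x,y,t)-\phi(|x-y|,t)$ has a positive supremum over $t_1\le t<T$, and let $(x_j,y_j,\tau_j)$ be a maximizing sequence. By \eqref{mod}, the distances $|x_j-y_j|$ stay in a compact subset of $(0,\infty)$. The times $\tau_j$ stay away from $T$. They also stay away from $t_1$, where $\omega=h$.

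Translate $x_j$ to the origin. By \eqref{mod} and the theorem of Ascoli-Arzel\`a, a subsequence of the translated pairs converges locally uniformly to an admissible pair, for which the supremum is attained. At the maximum point Lemma \ref{L:key} and \eqref{1d} give $\phi_t\le\kappa\phi_{ss}$, a contradiction. Letting $\ve\to0$, we obtain \eqref{semi}.

Finally, $\mathcal E(t)$ is the derivative at $s=0$ of $P_{T-t}\,\omega(\cdot,t)$. By \eqref{semi} and the semigroup property, the latter function is non-increasing in $t$, and it dominates $\omega(\cdot,T)$. Since it vanishes at $s=0$, the remaining claims follow.
\end{proof}

\begin{rmrk}
Theorem \ref{T:mon} is sharp. Let $h$ be an odd, Lipschitz, non-decreasing solution of $h_t=\kappa h_{ss}$ which is concave in $s>0$, for instance $h(s,t)=s$. Set
\[
u=h\Big(\frac{x_1}\theta,t\Big)^+,\qquad v=h\Big(\frac{x_1}{1-\theta},t\Big)^- .
\]
This pair is admissible, and $\omega=h$ by concavity. Thus equality holds in \eqref{semi}, and $\mathcal E$ is constant.
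\end{rmrk}

\section{The Friedland-Hayman inequality and blow-ups}\label{S:fh}

In this section $F=\tr$ and nothing depends on $t$. We call $(u,v)$ a \emph{harmonic pair} if $u,v\ge0$ are continuous, $uv=0$, $u$ is $p$-harmonic in $\{u>0\}$, and $v$ is $q$-harmonic in $\{v>0\}$. We call it a \emph{two-plane pair} if $u=A\ell^+$ and $v=B\ell^-$, where $A,B>0$ and $\ell$ is affine with $|D\ell|=1$. For a harmonic pair near the origin, the function
\[
J(r)=\sup\Big\{\frac{W(x,y)}{|x-y|}:\ x,y\in\overline B_r,\ x\ne y\Big\}
\]
is non-decreasing, and it is finite for small $r$ by Theorem \ref{T:main}. We first characterize the pairs for which the supremum is attained.

\begin{prop}\label{P:rigid}
Let $(u,v)$ be a harmonic pair in $\Rn$ with $W\le J_0\,|x-y|$ for some constant $J_0>0$. If equality holds at one point with $x\ne y$, then $(u,v)$ is a two-plane pair.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the set where equality holds and $x\ne y$. It is closed in $\{x\ne y\}$, and $\Psi=\log W-\log d$ attains its maximum on $\mathcal C$. Recall that $p$-harmonic functions are $C^1$, and smooth where their gradient does not vanish, see \cite{L}. On $\mathcal C$ we have $D\Psi=0$, that is,
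\begin{equation}\label{grad}
D\log u(x)=\frac e{\theta d},\qquad D\log v(y)=-\frac e{(1-\theta)d}.
\end{equation}
So $\Psi$ is smooth near $\mathcal C$. There we define $\Sigma$ by \eqref{Sigma}, with $\nu_1,\nu_2$ the directions of $Du(x)$, $Dv(y)$. The equations for $u$ and $v$ give
\[
\tr(\Sigma^TD^2\Psi\,\Sigma)=-\theta a^2|D\log u|^2-(1-\theta)b^2|D\log v|^2-\tr\big(\Sigma^TD^2[\log d]\,\Sigma\big).
\]
The right-hand side is a smooth function of $x-y$ and $D\Psi$. By \eqref{grad} and \eqref{1d}, it equals $-\kappa/d^2+\kappa/d^2=0$ when $D\Psi=0$. Hence, near $\mathcal C$,
\[
\tr(\Sigma^TD^2\Psi\,\Sigma)+\mathbf b\cdot D\Psi=0
\]
with a smooth vector field $\mathbf b$.

Bony's maximum principle \cite{Bo} states that, for such an equation, the maximum propagates along the integral curves of the vector fields $\Sigma\xi$, $\xi\in\Rn$. On $\mathcal C$ these fields are given by \eqref{Sigma0}. Their integral curves are therefore straight lines, along which $e$ is constant. It follows that, for some $z_0$ and $e$, the set $\mathcal C$ contains all the points
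\[
\big(z+\theta se,\ z-(1-\theta)se\big),\qquad z\in z_0+e^\perp,\quad s>0 .
\]
Let $\ell(x)=(x-z_0)\cdot e$. By \eqref{grad}, we have $D\log u=e/\ell$ in $\{\ell>0\}$ and $D\log v=e/\ell$ in $\{\ell<0\}$. Since $uv=0$, we conclude that $u=A\ell^+$ and $v=B\ell^-$.
\end{proof}

The next lemma shows that, when $J$ is almost constant, the supremum is almost attained by two points at a definite distance.

\begin{lemma}\label{L:hopf}
There is $d_0=d_0(n,p,q)\in(0,1)$ with the following property. Let $(u,v)$ be a harmonic pair in $\overline B_2$ with $0<J(2)<\infty$, and define $\delta\in[0,1]$ by
\[
\max\{W(x,y):\ |x|\le1,\ |x-y|=d_0\}=(1-\delta)\,J(2)\,d_0 .
\]
Then $J(0^+)\le(1-\delta/12)\,J(2)$.
\end{lemma}

\begin{proof}
We may assume that $J(2)=1$ and $\delta>0$. Let $\ve=\delta/3$, and on the set $\{|x|\le1,\ d\le d_0\}$ consider
\[
\Phi=\big(d-\ve d^{3/2}\big)\,\Xi(x),\qquad \Xi=1+\ve\big(2|x|^2-\tfrac14\big).
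\]
For $|x|=1$ we have $\Phi\ge(1-\ve)(1+\frac74\ve)\,d\ge d\ge W$. For $d=d_0$ we have $\Phi\ge(1-2\ve)d_0\ge W$. In the interior, Lemma \ref{L:pert} applies with $\eta=C\ve d$, and gives
\[
\HH[\Phi]\le\ve\,\Xi\,\big(-\tfrac34\kappa\,d^{-1/2}+C\big)<0
\]
if $d_0$ is small. By Lemma \ref{L:key}, $W-\Phi$ cannot have a positive maximum. Hence $W\le\Phi$, and $J(0^+)\le\Xi(0)=1-\ve/4$.
\end{proof}

\begin{thrm}[Friedland-Hayman inequality]\label{T:fh}
Let $(u,v)$ be a harmonic pair in $\Rn$, with $u,v\not\equiv0$ homogeneous of degrees $k_1,k_2>0$. Then
\[
\sqrt{p-1}\;k_1+\sqrt{q-1}\;k_2\ \ge\ \sqrt{p-1}+\sqrt{q-1}.
\]
Equality holds if and only if $(u,v)$ is a two-plane pair. In particular, $k_1+k_2\ge2$ when $p=q$.
\end{thrm}

\begin{proof}
The inequality follows from \eqref{acf}, by letting $r\to0$. If equality holds, then $W/d$ is invariant under dilations, so $J$ is a positive constant. Lemma \ref{L:hopf} then forces $\delta=0$, and Proposition \ref{P:rigid} applies. The converse is clear.
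\end{proof}

\begin{thrm}[Blow-ups]\label{T:blow}
Let $(u,v)$ be a Lipschitz continuous harmonic pair near the origin, with $u(0)=v(0)=0$. Let $(u_0,v_0)$ be any locally uniform limit of $(u(rx)/r,\,v(rx)/r)$ along a sequence $r\to0$.
\begin{itemize}
\item[1)] If $J(0^+)=0$, then $u_0\equiv0$ or $v_0\equiv0$.
\item[2)] If $J(0^+)>0$, then $u_0=A(x\cdot e)^+$ and $v_0=B(x\cdot e)^-$ for some unit vector $e$, and
\[
(\theta A)^\theta\big((1-\theta)B\big)^{1-\theta}=J(0^+).
\]
\end{itemize}
\end{thrm}

\begin{proof}
The limit is a harmonic pair in $\Rn$, and it satisfies $W\le J(0^+)\,d$. This proves 1). In case 2) we apply Lemma \ref{L:hopf} to the rescaled pairs. The corresponding numbers $\delta_r$ satisfy $J(0^+)\le(1-\delta_r/12)J(2r)$, so that $\delta_r\to0$. Hence the limit satisfies $W=J(0^+)\,d$ at some point with $d=d_0$. By Proposition \ref{P:rigid} it is a two-plane pair, and $\ell(0)=0$ since $u_0(0)=v_0(0)=0$. For such a pair the supremum of $W/d$ is $(\theta A)^\theta((1-\theta)B)^{1-\theta}$.
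\end{proof}

\section{Lipschitz continuity in two-phase problems}\label{S:lip}

We return to a general $F$ as in \eqref{F}. The only information that we need on the free boundary is that one phase cannot be very steep where the other has a moderate slope.

\begin{dfn}
Let $K>1$. A continuous function $w$ satisfies the condition $(T_K)$ if there are no interior point $z$ and $C^2$ function $\varphi$, with $\varphi(z)=w(z)=0$ and $|D\varphi(z)|=1$, such that $w\ge K\varphi^+-\varphi^-$ near $z$.
\end{dfn}

Suppose that $w$ satisfies $w_\nu^+=G(w_\nu^-)$ in the viscosity sense, where $G$ is increasing and unbounded. Then $w$ and $-w$ satisfy $(T_K)$ as soon as $K>G(1)$ and $G(K)>1$. We also observe that $(T_K)$ holds for every $K>1$ at points near which $w_t\ge\NN_pw-c$. Indeed, otherwise $\frac{K+1}2\varphi+N\varphi^2$ would touch $w$ from below for arbitrarily large $N$.

\begin{prop}\label{P:one}
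Let $(u,v)$ be an admissible pair in $\overline{Q_4}$, with $u,v\le M$, and suppose that $u-v$ satisfies $(T_K)$. Let $\bar u$ be continuous, with $u\le\bar u\le2u$. Assume that $\psi_t\ge\NN_p\psi$ whenever $\psi$ touches $\bar u$ from below at a point of $\{u>0\}$ where $|D\psi|\ge K$. Then
\[
u(x,t)\le\bar u(y,t)+C|x-y|,\qquad (x,t),(y,t)\in Q_1,
\]
where $C$ depends also on $K$ and $M$.
\end{prop}

\begin{proof}
By Theorem \ref{T:main} and a dilation, $W\le C_0|x-y|$ in $Q_2$. We claim that, for large $L$, no $C^2$ function $\psi$ with $|D\psi(z)|\ge L/4$ touches $\bar u$ from below at a point $z\in Q_2$ where $u(z)=0$.

Otherwise $u\ge\alpha\varphi$ near $z$, where $\varphi=\psi/|D\psi(z)|$ and $\alpha=|D\psi(z)|/2\ge L/8$. In particular, $v=0$ where $\varphi\ge0$. Let $(y,t)$ be close to $z$, with $\varphi(y,t)=-s<0$, and let $x=y+3sD\varphi(z)$. Then $\varphi(x,t)\ge s$, and so
\[
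(\alpha s)^\theta\,v(y,t)^{1-\theta}\le W(x,y,t)\le3C_0s .
\]
If $L$ is so large that $\alpha^\theta\ge3C_0$ and $\alpha\ge K$, we obtain $v(y,t)\le s$. Hence $u-v\ge K\varphi^+-\varphi^-$ near $z$, against $(T_K)$. This proves the claim.

Now take $\Phi$ as in \eqref{barrier}, with $\phi=d-\frac13d^{3/2}$, $d_1=1/4$ and $L$ large. We apply Lemma \ref{L:bar}, with $q=p$, to $Z=u(x,t)-\bar u(y,t)$. Suppose that $Z-\Phi$ has a positive maximum, at $(x_0,y_0,t_0)$. Then $u(x_0,t_0)>0$. Consider a function which touches $\bar u$ from below near $(y_0,t_0)$, with gradient close to $-D_y\Phi$. By \eqref{strict} its gradient has length at least $L/4\ge K$, and by the claim it touches at a point of $\{u>0\}$. So Lemma \ref{L:add} applies with $c=0$, and it contradicts \eqref{strict}. Thus $Z\le\Phi$, and we let $\sigma\to0$.
\end{proof}

\begin{thrm}[Optimal regularity]\label{T:fb}
Let $w\in C(\overline{Q_4})$, $|w|\le M$, satisfy
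\[
w_t=\NN_pw\ \text{ in }\{w>0\},\qquad w_t=\NN_qw\ \text{ in }\{w<0\},
\]
and suppose that $w$ and $-w$ satisfy $(T_K)$. Then
\[
|w(x,t)-w(y,t)|\le C|x-y|,\qquad (x,t),(y,t)\in Q_1,
\]
where $C$ depends only on $n,p,q,\lambda,\Lambda,K,M$.
\end{thrm}

\begin{proof}
The pair $(w^+,w^-)$ is admissible, and Proposition \ref{P:one} with $\bar u=w^+$ gives the estimate for $w^+$. For $w^-$ we exchange $p$ with $q$, and $F$ with $\tilde F$.
\end{proof}

Theorem \ref{T:fb} contains the elliptic case. In particular, Theorem \ref{T:blow} applies at every free boundary point of a stationary solution when $F=\tr$. We next turn to the functional
\[
\mathcal J(w)=\int\Big(|Dw^+|^p+|Dw^-|^q+\mu_+\chi_{\{w>0\}}+\mu_-\chi_{\{w<0\}}\Big)dx,\qquad \mu_\pm\ge0,
\]
defined when $w^+\in W^{1,p}$ and $w^-\in W^{1,q}$. For $\mu_\pm=0$, its local minimizers are continuous by \cite{CKS}.

\begin{cor}\label{C:min}
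For all $1<p,q<\infty$ and $n\ge2$, every continuous local minimizer of $\mathcal J$ is locally Lipschitz continuous.
\end{cor}

\begin{proof}
A continuous minimizer $w$ is $p$-harmonic in $\{w>0\}$ and $q$-harmonic in $\{w<0\}$. By Theorem \ref{T:fb} and symmetry, it suffices to verify $(T_K)$ for some $K=K(p,q,\mu_+)$.

Suppose that $w\ge K\varphi^+-\varphi^-$ near $x_0$, with $w(x_0)=\varphi(x_0)=0$ and $|D\varphi(x_0)|=1$. Let $A=K/2$ and $\Theta(s)=As^+-2s^-$, and put $Y=\Theta^{-1}(w)$. Then $Y\ge2\varphi^+-\frac12\varphi^-$. Consider
\[
g=\varphi+N\varphi^2-|x-x_0|^2+\ve .
\]
We choose $N$ large, and then $r$ small, so that in $B_r(x_0)$
\[
\Delta_pg>0,\qquad \Delta_qg>0,\qquad \tfrac12\le|Dg|\le2,\qquad Y\ge\varphi+N\varphi^2,
\]
where $\Delta_pg=\operatorname{div}(|Dg|^{p-2}Dg)$. For $0<\ve<r^2/4$, the open set $E=\{Y<g\}\cap B_r(x_0)$ contains $x_0$ and is compactly contained in $B_r(x_0)$. Let $\tilde w$ be equal to $\Theta(g)$ in $E$, and to $w$ elsewhere.

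By convexity,
\[
|\xi|^p\ge p\,|Dg|^{p-2}Dg\cdot\xi-(p-1)|Dg|^p,
\]
with equality for $\xi=Dg$. We use this with $\xi=DY$ on $E\cap\{Y>0\}$, and the same inequality with exponent $q$ on $E\cap\{Y\le0\}$. After an integration by parts we find
\begin{align*}
\mathcal J(w)-\mathcal J(\tilde w)\ge{}&\int_E\Big(pA^p\,(g^+-Y^+)\,\Delta_pg+q2^q\,(Y^--g^-)\,\Delta_qg\Big)dx\\
&+\int_{E\cap\{Y\le0<g\}}\Big((p-1)A^p|Dg|^p-(q-1)2^q|Dg|^q-\mu_+\Big)dx .
\end{align*}
The first integral is positive. The second is nonnegative if $(p-1)(A/2)^p\ge(q-1)4^q+\mu_+$. For such $K$ we have contradicted the minimality of $w$.
\end{proof}

We conclude with the singular perturbation problem of combustion theory. For the heat equation the following result is due to Caffarelli \cite{C2}. No assumption is made on the sign of the solution.

\begin{thrm}\label{T:sp}
Let $0<\ve\le1/4$, and let $\beta_\ve$ be continuous, with $0\le\beta_\ve\le\frac M\ve\chi_{(0,\ve)}$. Let $w\in C(\overline{Q_8})$, $|w|\le M$, solve
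\[
w_t=\NN_pw-\beta_\ve(w).
\]
Then $|w(x,t)-w(y,t)|\le C|x-y|$ in $Q_1$, where $C$ depends only on $n,p,\lambda,\Lambda,M$.
\end{thrm}

\begin{proof}
We take $q=p$. The pair $(w^+,w^-)$ is admissible, and $\pm w$ satisfy $(T_K)$ for every $K>1$, as observed above. Proposition \ref{P:one}, applied to $(w^-,w^+)$ with $\bar u=w^-$, shows after a dilation that $w^-$ is uniformly Lipschitz in $x$ in $Q_2$.

For $w^+$ we use $\bar u=\Theta(w^+)$, where now $\Theta(s)=s+\ve(1-e^{-s/\ve})$. For $s\ge0$ we have
\[
s\le\Theta(s)\le\min\{2s,\,s+\ve\},\qquad 1\le\Theta'\le2,\qquad \Theta''<0,
\]
and $\Theta''\le-1/(3\ve)$ on $(0,\ve)$. If $\psi$ touches $\bar u$ from below at a point where $w>0$ and $D\psi\neq0$, then $\Theta^{-1}(\psi)$ touches $w$ from below. By \eqref{F},
\[
\psi_t-\NN_p\psi\ge-\Theta'(w)\,\beta_\ve(w)+\lambda a^2\,\frac{|\Theta''(w)|}{\Theta'(w)^2}\,|D\psi|^2 .
\]
The right-hand side is nonnegative when $\lambda a^2|D\psi|^2\ge24M$. So Proposition \ref{P:one} applies, with $K$ independent of $\ve$. Altogether,
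\begin{equation}\label{large}
|w(x,t)-w(y,t)|\le C_1\big(|x-y|+\ve\big)\qquad\text{in }Q_2 .
\end{equation}

It remains to consider distances smaller than $\ve$. We apply Lemma \ref{L:bar} to $Z=w(x,t)-w(y,t)\le2M$, with
\[
d_1=\ve,\qquad \phi(d)=d-\tfrac16d^{3/2}-\frac{d^2}{8\ve}.
\]
This profile satisfies \eqref{prof}, and $\phi''=-\frac18d^{-1/2}-\frac1{4\ve}$. If $L>4C_1$, then \eqref{large} excludes a positive maximum of $Z-\Phi$ with $d=\ve$. At a positive maximum with $d<\ve$, Lemma \ref{L:add} and \eqref{strict} give
\[
-\frac M\ve\le\HH[\Phi]-\Phi_t\le-\frac{\lambda\kappa L}{8\ve}.
\]
This is impossible for $L>8M/(\lambda\kappa)$. Hence $Z\le\Phi$. Letting $\sigma\to0$, and recalling \eqref{large}, we complete the proof.
\end{proof}

\begin{thebibliography}{CKS}

\bibitem[ACF]{ACF} H. W. Alt, L. A. Caffarelli and A. Friedman, \emph{Variational problems with two phases and their free boundaries}, Trans. Amer. Math. Soc. \textbf{282} (1984), 431--461.

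\bibitem[AC]{AC} B. Andrews and J. Clutterbuck, \emph{Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue}, Anal. PDE \textbf{6} (2013), 1013--1024.

\bibitem[A]{A} G. Aronsson, \emph{Construction of singular solutions to the $p$-harmonic equation and its limit equation for $p=\infty$}, Manuscripta Math. \textbf{56} (1986), 135--158.

\bibitem[BG]{BG} A. Banerjee and N. Garofalo, \emph{Gradient bounds and monotonicity of the energy for some nonlinear singular diffusion equations}, Indiana Univ. Math. J. \textbf{62} (2013), 699--736.

\bibitem[Bo]{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem[C1]{C1} L. A. Caffarelli, \emph{A monotonicity formula for heat functions in disjoint domains}, in: Boundary value problems for partial differential equations and applications, Masson, Paris, 1993, 53--60.

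\bibitem[C2]{C2} L. A. Caffarelli, \emph{Uniform Lipschitz regularity of a singular perturbation problem}, Differential Integral Equations \textbf{8} (1995), 1585--1590.

\bibitem[CS]{CS} L. A. Caffarelli and S. Salsa, \emph{A geometric approach to free boundary problems}, Grad. Stud. Math. 68, Amer. Math. Soc., 2005.

\bibitem[CKS]{CKS} M. Colombo, S. Kim and H. Shahgholian, \emph{A transmission problem with $(p,q)$-Laplacian}, Comm. Partial Differential Equations \textbf{48} (2023), 315--349.

\bibitem[CIL]{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992), 1--67.

\bibitem[DS]{DS} D. De Silva and O. Savin, \emph{Lipschitz regularity of solutions to two-phase free boundary problems}, Int. Math. Res. Not. (2019), 2204--2222.

\bibitem[DK]{DK} S. Dipierro and A. L. Karakhanyan, \emph{Stratification of free boundary points for a two-phase variational problem}, Adv. Math. \textbf{328} (2018), 40--81.

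\bibitem[FH]{FH} S. Friedland and W. K. Hayman, \emph{Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions}, Comment. Math. Helv. \textbf{51} (1976), 133--161.

\bibitem[IL]{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem[JS]{JS} T. Jin and L. Silvestre, \emph{H\"older gradient estimates for parabolic homogeneous $p$-Laplacian equations}, J. Math. Pures Appl. \textbf{108} (2017), 63--87.

\bibitem[JLM]{JLM} P. Juutinen, P. Lindqvist and J. J. Manfredi, \emph{On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation}, SIAM J. Math. Anal. \textbf{33} (2001), 699--717.

\bibitem[KS]{KS} S. Kim and H. Shahgholian, \emph{Almost minimizers to a transmission problem for $(p,q)$-Laplacian}, Nonlinear Anal. (2024).

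\bibitem[K]{K} N. J. Korevaar, \emph{Convex solutions to nonlinear elliptic and parabolic boundary value problems}, Indiana Univ. Math. J. \textbf{32} (1983), 603--614.

\bibitem[Kr]{Kr} I. N. Krol', \emph{The behavior of the solutions of a certain quasilinear equation near zero cusps of the boundary}, Trudy Mat. Inst. Steklov. \textbf{125} (1973), 140--146.

\bibitem[LY]{LY} S.-C. Lee and H. Yun, \emph{Time derivative estimates for normalized parabolic $p$-Laplace equations}, arXiv:2609.15501.

\bibitem[L]{L} J. L. Lewis, \emph{Regularity of the derivatives of solutions to certain degenerate elliptic equations}, Indiana Univ. Math. J. \textbf{32} (1983), 849--858.

\bibitem[LR]{LR} T. Lindvall and L. C. G. Rogers, \emph{Coupling of multidimensional diffusions by reflection}, Ann. Probab. \textbf{14} (1986), 860--872.

\bibitem[S]{S} M. Struwe, \emph{On the evolution of harmonic maps in higher dimensions}, J. Differential Geom. \textbf{28} (1988), 485--502.

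\end{thebibliography}

\end{document}
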